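\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thm-restate}
\usepackage{hyperref,cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rank}{\mathrm{rank}}

\begin{document}

\title{Random Surcharges, Cluster Hierarchies,\\ and Quantum Minimum-Cost Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a quantum algorithm that finds an exact minimum-cost flow in $\sqrt{m(n+k)}\cdot n^{o(1)}$ time, where $k$ is the number of arcs used by the sparsest optimal flow and the input numbers are polynomially bounded integers. For $k\ge n$, this is optimal up to the factor $n^{o(1)}$. In particular, the assignment problem and exact optimal transport on an $n\times n$ cost matrix can be solved in $n^{3/2+o(1)}$ quantum time. No truly subquadratic running time was known for these problems, and the best query bound for assignment was $\tilde O(n^{11/6})$.

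The algorithm improves a dual solution by shifting it along cuts, and uses Grover search to discover the arcs that are about to become tight. We maintain a hierarchy of overlapping expanders in which vertices rarely move relative to their clusters, so that an adjacency list is searched only $n^{o(1)}$ times on average. The same fact gives the whole trajectory a short description, which lets a sampling argument bound the number of arcs discovered. Capacities are handled by a random perturbation of the costs.
\end{abstract}

\section{Introduction}

An instance of minimum-cost flow consists of a directed graph with costs and capacities on its arcs and demands on its vertices, and asks for the cheapest flow that meets the demands. Its special cases include the assignment problem~\cite{Kuh55}, optimal transport, and shortest paths with negative lengths. Classical algorithms now solve it almost as fast as they can read the input~\cite{CKL22,BCK24,NL26}. A quantum algorithm need not read the input: minimum spanning trees, shortest paths~\cite{DHHM06}, and spectral sparsifiers~\cite{AW22} can all be computed in $\tilde O(\sqrt{mn})$ time.\footnote{The notation $\tilde O(\cdot)$ hides powers of $\log n$.} Flow problems have resisted this kind of speedup. Apers and de Wolf~\cite{AW22} ask for one for maximum flow, and even for the assignment problem, subquadratic bounds are known only for the number of queries~\cite{Sen26}.

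We show that finding an optimal flow costs little more than listing its arcs would if they were marked in advance.

\begin{theorem}\label{thm:main}
There is a quantum algorithm that, given a feasible minimum-cost flow instance with polynomially bounded integer data, outputs an optimal flow with high probability in time $\sqrt{m(n+k)}\cdot n^{o(1)}$. Here $k$ is the least number of arcs with non-zero flow in an optimal flow, and it need not be known.
\end{theorem}

Many problems always have an optimal solution with $k=O(n)$.

\begin{corollary}\label{cor:main}
For polynomially bounded integer data, uncapacitated minimum-cost flow with a finite optimum and maximum-weight bipartite matching can be solved in $\sqrt{mn}\cdot n^{o(1)}$ quantum time. Assignment and exact optimal transport on an $n\times n$ cost matrix can be solved in $n^{3/2+o(1)}$ quantum time.
\end{corollary}

The exponent $3/2$ is optimal already for deciding whether a bipartite graph has a perfect matching~\cite{Zha05}. The dependence on $k$ is optimal too. Take $m$ unit-capacity arcs from one vertex set to another, and close them into cycles through one extra vertex using free arcs of large capacity. Give cost $-1$ to at most $k\le m/2$ hidden arcs and cost $+1$ to the rest. The optimal circulation reveals the hidden arcs, which takes $\Omega(\sqrt{mk})$ queries~\cite{BBC01}.

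\subsection{Our Techniques}

Suppose first that there are no capacities. The dual program asks for vertex potentials under which every arc has non-negative slack. A cutting plane method solves it after finding $\tilde O(n)$ violated arcs, but one Grover search per arc costs $n\sqrt m\ge m$ in total. To reach $\sqrt{mn}$, we search one adjacency list at a time, and each list only $n^{o(1)}$ times on average. The obstacle is that fast dual algorithms~\cite{BCK24} shift the potentials of a large set of vertices in every step, and each shift may tighten unseen arcs anywhere in the graph.

For each scale $\sigma$, we maintain overlapping clusters of vertices. A cluster stores the potentials of its vertices, relative to a center, to accuracy $O(\sigma)$. These \emph{offsets} estimate the slack of every arc in the cluster, and we search a vertex again only when one of its offsets is reset or its cluster splits. Each cluster is an expander made of smaller clusters and of known arcs with small slack. Moving a vertex relative to its cluster therefore disturbs about $K$ known arcs, where $K$ is a parameter. If $M$ arcs become known, there are only about $M/K$ resets.

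It remains to bound $M$. We give the arcs geometrically distributed random ranks. An arc of higher rank is discovered at a larger slack, and then receives a steep barrier that stops its slack from halving. The only way for it to reach the slack at which the next lower rank is discovered is to be cut when a cluster splits, and this happens at most $Kn$ times. As in Clarkson's algorithm~\cite{Cla95}, a set that contains few sampled arcs is small, provided that we can afford a union bound over all such sets. Here the sets are determined by the history of the offsets. Up to factors $n^{o(1)}$, this history has $n+M/K$ bits, and we obtain $M\lesssim Kn+M/K$. A large enough $K=n^{o(1)}$ gives $M\le n^{1+o(1)}$.

With capacities, the dual may violate an arc for a price, and a near-optimal dual may violate far more than $k$ arcs. We add a random \emph{surcharge} to every cost, smaller for higher ranks. After this perturbation, every near-optimal dual leaves all but $(n+k)n^{o(1)}$ arcs with a comfortable slack.

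\subsection{Related Work}

Quantum algorithms for matchings and flows go back to Ambainis and \v Spalek~\cite{AS06}. Blikstad et al.~\cite{BBE22} find a maximum unweighted bipartite matching with $\tilde O(n^{3/2})$ queries, and this query bound was recently extended to general graphs~\cite{TQ26}. Senge~\cite{Sen26} reports $\tilde O(n^{11/6})$ queries for assignment. None of these three results gives subquadratic time. Ashvinkumar et al.~\cite{ABC24} compute shortest paths with negative lengths using $\sqrt{mn}\cdot n^{o(1)}$ queries. Mirsohi, Irani, and Goodrich~\cite{MIG26} solve weighted matching, in general graphs, in $\tilde O(nm^{2/3})$ time. Quantum interior point methods~\cite{AG23} are sublinear only for linear programs much taller than a flow problem, and quantum Sinkhorn methods for transport~\cite{ASA26} depend polynomially on the inverse error.

Our descent is based on the dual interior point method of van den Brand et al.~\cite{BCK24}, and we use two of their data structures. The comparison with an optimal solution in \Cref{lem:progress} adapts the argument of~\cite{CKL22,BCK24}. Running their data structure on a different energy with lazily updated weights, as in \Cref{lem:stability,lem:decrease}, follows Li~\cite{Li26}. Expanders are used to detect changing slacks in~\cite{BLN20}. Our cluster hierarchy is related to expander hierarchies~\cite{GRST21}, to their maintenance by sparse cuts~\cite{HKPW23}, and to decremental neighborhood covers~\cite{Chu21}, where clusters also split with overlap.

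\subsection{Preliminaries}

The input is a simple directed graph $G=(V,E)$ with $n$ vertices and $m\ge n$ arcs. The costs $c_e$, capacities $u_e\ge1$, and demands $b_v$ are integers of absolute value at most $W=n^{O(1)}$. A \emph{flow} is a vector $0\le f\le u$ with net inflow $b_v$ at each vertex $v$, and $\OPT$ is the least cost of a flow. We assume that $n$ is large, and $\log$ has base $2$.

Given a \emph{potential} $y:V\to\mathbb R$, the \emph{slack} of an arc $e=(v,w)$ is $s_e(y)=c_e+y(v)-y(w)$. Writing $t_+=\max\{t,0\}$, the dual objective is
\[ h(y)=\langle b,y\rangle-\sum_{e\in E}u_e\,(-s_e(y))_+ . \]
By linear programming duality, $\max_yh(y)=\OPT$. We call $\OPT-h(y)$ the \emph{gap} of $y$. For $E'\subseteq E$, define $h_{E'}$ and $\OPT(E')$ in the same way on the graph $(V,E')$. Then $\sup_yh_{E'}(y)=\OPT(E')\ge\OPT$, with value $+\infty$ if $E'$ supports no flow.

We use the model of~\cite{AW22}. The algorithm can query vertex degrees and, in superposition, the $i$th arc entering or leaving a vertex, with its cost and capacity. It has a memory that is written classically and read in superposition (QRAM). Time counts gates, queries, and memory operations. \emph{High probability} is probability $1-O(1/n)$. We need two facts about this model.
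\begin{itemize}
\item Grover search~\cite{Gro96} lists all $t$ marked items among $d$ items, with error probability $n^{-10}$, using $\tilde O(\sqrt{d(t+1)})$ time and tests. We assume below that no search fails.
\item A time-$T$ algorithm that queries a uniformly random string can be simulated without the string in $\tilde O(T)$ time, with the same output distribution~\cite[Claim 1]{AW22}. We may therefore give independent random labels to all arcs.
\end{itemize}
Everything other than Grover search is classical. Step sizes and weights are stored to $\tilde O(1)$ bits. The constants in the analysis leave room for this rounding, and we omit it.

Let $\alpha=n^{o(1)}$, with $\alpha\ge1$, bound the approximation factors in \Cref{thm:ratio} and \Cref{lem:detect}. Throughout, we set
\[ p=\lceil3\log n\rceil,\quad L=\lceil\log^2n\rceil,\quad R=2\alpha L^2,\quad J=\left\lceil\sqrt{\log n/\log R}\right\rceil,\quad B=2^{\lceil5\log n/J\rceil}. \]
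Since $\log R=o(\log n)$, both $R^J$ and $B$ are $n^{o(1)}$.

\subsection{Preprocessing the Graph}

Add a vertex $r$ of demand $0$, and join it to every other vertex in both directions by \emph{hub arcs} of cost $nW$ and capacity $W+1$. The original instance has an optimal potential, given by distances in an optimal residual graph, whose values differ by less than $nW$. It extends to $r$ so that all hub arcs have positive slack. Hence the optimal flows do not change. From now on, $G,n,m,W$ refer to the new instance. The hub arcs keep potentials bounded.

\begin{lemma}\label{lem:bounded}
Replace the costs by any real numbers of absolute value $n^{O(1)}$. If $y$ has gap $n^{O(1)}$, then $|y(v)-y(r)|\le n^{O(1)}$ for all $v$.
\end{lemma}
\begin{proof}
Let $C=\max_e|c_e|$ and $t_v=|y(v)-y(r)|$. One of the hub arcs at $v\ne r$ has slack at most $C-t_v$, and its capacity is at least $|b_v|+1$. Since the demands sum to zero,
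\[ h(y)\le\sum_v\big(|b_v|t_v-(|b_v|+1)(t_v-C)_+\big)\le\sum_v\big(|b_v|C-(t_v-C)_+\big). \]
The claim follows because $h(y)\ge-n^{O(1)}$.
\end{proof}

\section{Random Surcharges}

This section perturbs the costs so that near-optimal potentials have few arcs of small or negative slack. It then states the data structure that we use to move the potentials.

A \emph{ranking} gives each arc an independent rank in $\{0,\dots,J\}$ with $\Pr[\rank(e)\ge j]=B^{-j}$. For $Q\subseteq E$, let $\#_j(Q)$ be the number of arcs in $Q$ of rank at least $j$.

\begin{lemma}[Sampling]\label{lem:sampling}
Let $t\ge n$, and fix a family of at most $2^t$ subsets of $E$. With probability $1-O(n^{-3})$, no arc has rank $J$, and every set $Q$ in the family satisfies
\[ \#_j(Q)\le2B\cdot\#_{j+1}(Q)+8Bt\qquad\text{for all }0\le j<J. \]
\end{lemma}
\begin{proof}
Some arc has rank $J$ with probability at most $m/B^J\le n^{-3}$. Fix $Q$ and $j$, and condition on $\#_j(Q)$. If it is at most $8Bt$, the inequality holds. Otherwise, $\#_{j+1}(Q)$ is binomial with mean $\#_j(Q)/B>8t$, and by the Chernoff bound it is below half of its mean with probability at most $e^{-t}$. These failure probabilities sum to at most $J(2/e)^t$.
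\end{proof}

Fix a ranking. From here on, $k$ denotes any number in $[n,m]$ such that some optimal flow has a support $F$ of size at most $k$. For $\tau>0$, the \emph{surcharge} of $e$ is $\tau_e=\tau\cdot4^{-\rank(e)}$, and the \emph{$\tau$-instance} has costs $c_e+\tau_e/u_e$. Its optimum and dual objective satisfy
\[ \OPT\le\OPT_\tau\le\OPT+\tau k,\qquad h_\tau(y)=\langle b,y\rangle-\sum_e\big(-u_es_e(y)-\tau_e\big)_+, \]
where $s_e$ is the slack under the original costs. Call an arc \emph{critical} for $(y,\tau)$ if $-u_es_e(y)>\tau_e/2$. Let $\Xi=14JBL\cdot4^J=n^{o(1)}$.

\begin{lemma}[Few critical arcs]\label{lem:critical}
With high probability, the following holds for all $y$, all $\tau>0$, and all $D\ge\tau k$. If $\OPT_\tau-h_\tau(y)\le D$, then at most $\Xi D/\tau$ arcs are critical for $(y,\tau)$.
\end{lemma}
\begin{proof}
The sets $\{e:-u_es_e(y)>\theta\}$ are determined by the signs of $m$ affine functions of $(y,\theta)\in\mathbb R^{n+1}$, so there are $m^{O(n)}\le2^{Ln}$ of them. Apply \Cref{lem:sampling} to this family with $t=Ln$.

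By duality on $(V,F)$, we have $h_F(y)\le\OPT$. Hence
\[ \OPT-D\le h_\tau(y)\le\OPT+\tau k-\sum_{e\notin F}\big(-u_es_e(y)-\tau_e\big)_+, \]
and the last sum is at most $2D$. For $j<J$, let $Q_j=\{e:-u_es_e(y)>\tau4^{-j}/2\}$. An arc in $Q_j\setminus F$ of rank at least $j+1$ contributes at least $\tau4^{-J}$ to the sum. Therefore
\[ \#_{j+1}(Q_j)\le k+2\cdot4^JD/\tau\le3\cdot4^JD/\tau. \]
A critical arc of rank $j$ lies in $Q_j$. So the number of critical arcs is at most
\[ \sum_{j<J}\#_j(Q_j)\le J\big(6B\cdot4^JD/\tau+8BLn\big)\le\Xi D/\tau, \]
where we use $n\le k\le D/\tau$.
\end{proof}

\subsection{Dynamic Data Structure}

We state the minimum ratio cut data structure of van den Brand et al.\ in the rescaled form given in~\cite{Li26}. For a vertex set $Y$, let $\partial Y$ be the set of edges with exactly one endpoint in $Y$.

\begin{theorem}[Definition 5.2 and Theorem 5.4 of~\cite{BCK24}]\label{thm:ratio}
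Consider a connected undirected graph of size at most $n^3$ with edge weights $x(\cdot)\in[1/U,U]$, where $\log U=\tilde O(1)$. Its vertices carry a potential $y$ and a gradient $g$ whose entries lie in $[-U,U]$ and sum to zero. For any $\epsilon>0$, there is a deterministic data structure with the following properties.
\begin{itemize}
\item It can insert or delete an edge, transfer gradient between two vertices, and return a value $y(v)$.
\item It holds numbers $\gamma\le0<\lambda$ and an implicit set $X$ such that $g(X)=\gamma$, $x(\partial X)\le\lambda$, and $\gamma/\lambda\le\frac1\alpha\min_Yg(Y)/x(\partial Y)$, where $Y$ ranges over non-empty proper vertex sets.
\item Given $0<\eta\le1/\lambda$, it can \emph{toggle}, adding $\eta$ to $y$ on $X$. It then \emph{reports} a set of edges, including each $e=\{v,w\}$ for which $x(e)(y(v)-y(w))$ has moved by at least $\epsilon$ since $e$ was inserted or last reported.
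\end{itemize}
Each operation takes amortized $n^{o(1)}$ time, and $T$ toggles report $n^{o(1)}T/\epsilon$ edges in total.
\end{theorem}

\section{Minimum-Cost Flow Algorithm}

The algorithm is a sequence of \emph{phases}, each of which shrinks the gap in some $\tau$-instance. Most of this section proves the following guarantee. In its statement and proof, slacks, gaps, and optima all refer to the given costs.

\begin{theorem}[One phase]\label{thm:phase}
Consider the preprocessed graph with any costs of absolute value $n^{O(1)}$, each computable in $\tilde O(1)$ time. Suppose we are given numbers $n^{-O(1)}\le D\le n^{O(1)}$ and $n\le q\le n^{5/2}$, and a potential $y$ of gap at most $D$ such that all but at most $q$ arcs satisfy $u_es_e(y)\ge D/q$. Then in $(\sqrt{mq}+q)n^{o(1)}$ quantum time, with probability $1-O(n^{-3})$, we can find a potential of gap at most $(1-\frac1{8p})D$ and a set $E'$ of $qn^{o(1)}$ arcs with $\OPT(E')\le\OPT+4pD$.
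\end{theorem}

A phase relies on a second data structure, whose construction is deferred to \Cref{sec:hierarchy}.

\begin{restatable}[Cluster hierarchy]{definition}{HierarchyDefinition}
A \emph{cluster hierarchy} is a rooted tree of non-empty subsets of $V$, called \emph{clusters}. The root is $V$ and has level $L$. Every other cluster is contained in its parent and lies one level below it. Initially, there is one cluster $V$ on each level $0,\dots,L$.

A \emph{split} replaces a cluster $C$ of level $i<L$ by two possibly overlapping siblings with $C'\cup C''=C$, and attaches each child of $C$ to a sibling that contains it. We call $C'$ \emph{new}, while $C''$ keeps the name of $C$. A \emph{link} is a pair of vertices with a \emph{height} in $\{0,\dots,L\}$. The split \emph{severs} the links of height at most $i$ that are contained in $C$ but in neither $C'$ nor $C''$.
\end{restatable}

Let $\omega_0(v)=1+\deg(v)n/m$, where $\deg(v)$ counts arcs in both directions. Thus $\omega_0(V)=3n$.

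\begin{restatable}{theorem}{HierarchyTheorem}\label{thm:hierarchy}
Let $1\le K\le M$ and $n\le M\le n^{11/4}$. Consider a multiset of links undergoing $T$ insertions, deletions, and height changes, of which at most $M$ are insertions. A deterministic data structure maintains a cluster hierarchy and weights $\omega(v)\ge\omega_0(v)$ in total time $(M+T)n^{o(1)}$. At any time, it either offers a split, which it performs on request, or is \emph{settled}. Moreover:
\begin{enumerate}
\item[(a)] Each vertex is in at most $2L$ clusters, and $\omega(V)\le6n$.
\item[(b)] Summed over all splits, the weights $\omega_0(C')$ of the new clusters total at most $2L^2n$, and the numbers of severed links total at most $Kn$.
\item[(c)] When it is settled, every $d:V\to\mathbb R$ can be extended to the clusters so that
\[ \sum_{i<L}\ \sum_{C\text{ of level }i}\ \sum_{v\in C}\frac{\omega(v)\,|d(v)-d(C)|}{R^i}\le\frac{2LR}K\sum_{\text{links }\{v,w\}}\frac{|d(v)-d(w)|}{R^{\mathrm{height}(\{v,w\})}}. \]
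\end{enumerate}
\end{restatable}

We now describe a phase. It draws a fresh ranking, independent of its input, and uses the parameters
\begin{gather*}
\theta_j=(8R)^{j+1},\qquad\Lambda=\theta_J,\qquad\Gamma=2LR\Lambda,\qquad Z=1200\,\alpha\Gamma pLJB,\qquad\epsilon=\frac1{100\alpha p},\\
K=16L^2Z\lceil q/n\rceil,\qquad M=6JBKn,\qquad N=12pLM,\qquad\mu=D/N.
\end{gather*}
The numbers $\Lambda,\Gamma,Z,1/\epsilon$ are $n^{o(1)}$, while $M$ and $N$ are $qn^{o(1)}$. By \Cref{lem:bounded}, we can choose $S=n^{O(1)}$ so that $D$, all $|c_e|$, and all values $|y(v)-y(r)|$ of potentials with gap at most $2D$ are at most $S/10$. We also require $D/(qu_e)\ge n/S$ for all arcs. The \emph{scale} of level $i$ is $\sigma_i=R^i/S$, so $\sigma_L\ge S$.

\paragraph{Barriers.} A \emph{barrier} is attached to an arc whose current slack $\rho$ is positive. When the slack later equals $s$, the barrier has energy
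\[ \psi(s)=(\rho/s)^p+\ln(S/s). \]
It stores a \emph{recorded slack} $\tilde s$, initially $\rho$, and has \emph{weight}
\[ \tilde x=-\psi'(\tilde s)=\frac{p(\rho/\tilde s)^p+1}{\tilde s}\ge\frac1{\tilde s}. \]

To \emph{subdivide} an arc $e=(v,w)$, we delete its barriers and add a vertex $z_e$ with an arc $(z_e,v)$ of cost $0$ and an arc $(z_e,w)$ of cost $c_e$. These have slacks $\zeta_e=y(z_e)-y(v)$ and $s_e+\zeta_e$. We choose $y(z_e)$ so that $\zeta_e=(-s_e)_++\mu/u_e$, and attach a barrier to both new arcs. Arcs of $G$ that have not been subdivided are \emph{intact}. The phase begins by subdividing the hub arcs and all arcs with $u_es_e<D/q$, which it finds by Grover search. Define
\[ \hat h=\langle b,y\rangle-\sum_{e\text{ subdivided}}u_e\zeta_e,\qquad\Psi=\sum_{\text{barriers}}\psi(s),\qquad\Phi=\frac{\OPT-\hat h}\mu+\Psi. \]
We call $\Phi$ the \emph{total energy}.

\paragraph{Offsets.} Each cluster $C$ of level $i<L$ has an auxiliary vertex $z_C$, its \emph{center}, with $y(z_C)=y(r)$ when $C$ is created. Each $v\in C$ has an \emph{offset} $o_C(v)$. When $C$ is created, and whenever the offset is \emph{reset}, we set it to the multiple of $\sigma_i$ nearest to $y(v)-y(z_C)$. Offsets in the root are zero. The \emph{estimate} in $C$ of an arc $e=(v,w)$ with $v,w\in C$ is $c_e+o_C(v)-o_C(w)$.

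The \emph{base level} $\ell(e)$ is the largest $i$ with $\Lambda\sigma_i\le D/(qu_e)$. By the choice of $S$, we have $0\le\ell(e)<L$. The \emph{level} of $e$ is the least $i\ge\ell(e)$ such that a cluster of level $i$ contains both endpoints, and these clusters are the \emph{homes} of $e$. The level starts at $\ell(e)$ and never falls. A split raises it by at most one, because the parent of a home contains both endpoints.

\paragraph{Walls.} A barrier on an intact arc is called a \emph{wall}. An arc receives at most one wall for each level, according to the following invariant.
\begin{quote}
$(\ast)$ If an intact arc $e$ of level $i$ has estimate at most $\theta_{\rank(e)}\sigma_i$ in one of its homes, then $e$ has a level-$i$ wall.
\end{quote}
To \emph{scan} a vertex, we find its incident arcs that violate $(\ast)$ by Grover search and add their walls. Each wall is a link in \Cref{thm:hierarchy}, whose height is the least $i$ with $\tilde s\le\Lambda\sigma_i$.

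\paragraph{Steps.} We apply \Cref{thm:ratio} to a graph on $V$, the vertices $z_e$, and the centers. It has an edge of weight $\tilde x$ for each barrier. For each cluster $C$ of level $i<L$ and each $v\in C$, it has a \emph{spoke} $\{v,z_C\}$ of weight $K\omega(v)/(\Gamma\sigma_i)\ge1/\sigma_i$. The gradient is
\[ g=-\frac1\mu\nabla\hat h-\sum_{\text{barriers}}\tilde x\,\nabla s, \]
which is $\nabla\Phi$ evaluated at the recorded slacks. We change the weight of an edge by reinserting it. Auxiliary vertices come from a pool of $2M$ spare vertices, each joined to $r$ by a unit edge until it is used; we set its potential at that time by storing an additive correction. The hub arcs keep the graph connected.

The phase applies the first of the following rules that is applicable, until none is.
\begin{enumerate}
\item If a barrier has been reported, record its current slack, and update its weight, the gradient, and its link if it is a wall.
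\item If a spoke $\{v,z_C\}$ of level $i$ has been reported or reinserted, check whether $o_C(v)$ differs from $y(v)-y(z_C)$ by at least $\sigma_i$. If so, reset it and scan $v$.
\item If a wall on $e$ has weight greater than $u_e/(4L\mu)$, subdivide $e$.
\item If a split is offered, perform it and scan all vertices of the new cluster.
\end{enumerate}
If now $\gamma/\lambda>-1/(2\alpha)$, the phase stops and returns $y$ and the set $E'$ of arcs that are subdivided or have a wall. Otherwise it takes a \emph{step}, toggling with $\eta=\epsilon/\lambda$, and goes back to the rules. In a step, each edge of $\partial X$ has \emph{movement} equal to $\eta$ times its weight. The total movement of a step is at most $\epsilon$.

We assume that no arc has rank $J$. Then $(\ast)$ holds at the start, when intact arcs have slack at least $\Lambda\sigma_{\ell(e)}$. The level, homes, and estimates of an arc change only if an endpoint has an offset reset or lies in a new cluster, and then that endpoint is scanned. So $(\ast)$ holds before every split and every step.

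Until \Cref{lem:count}, we consider only the part of the phase in which at most $M$ barriers have been created. That lemma shows that this is the whole phase.

\subsection{Stability}

We first check that weights and estimates stay accurate, and that no intact arc is violated.

\begin{lemma}[Stability]\label{lem:stability}
The following hold between steps and along the line segment traversed by each step.
\begin{enumerate}
\item[(i)] Every barrier satisfies $|s/\tilde s-1|\le2\epsilon$ and $|\psi'(s)+\tilde x|\le\tilde x/(4\alpha)$.
\item[(ii)] Every estimate in a cluster of level $i<L$ is within $4\sigma_i$ of the slack.
\item[(iii)] Every intact arc $e$ has positive slack, and slack at least $\sigma_{\ell(e)}$ if it has no wall.
\end{enumerate}
Consequently, $\hat h\le h(y)\le\OPT$.
\end{lemma}
\begin{proof}
Before a step, the weighted potential difference of any edge has changed by less than $\epsilon$ since we last examined it. The step changes it by at most $\epsilon$ more.

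For a barrier, this gives $|s-\tilde s|\le2\epsilon/\tilde x\le2\epsilon\tilde s$. So $-\psi'(s)/\tilde x$ lies between $(1+2\epsilon)^{-(p+1)}$ and $(1-2\epsilon)^{-(p+1)}$, which proves (i). For a spoke, the potential difference changes by at most $2\epsilon\sigma_i\le\sigma_i$. Its offset therefore has error at most $2\sigma_i$, which proves (ii).

Property (iii) holds initially, and (i) preserves it for arcs with a wall. Before a step, an intact arc of level $i$ with no wall has estimate greater than $\theta_0\sigma_i$ by $(\ast)$. This forces $i<L$, since the estimate in the root is $c_e\le\sigma_L$. By (ii), its slack stays above $(\theta_0-4)\sigma_i\ge\sigma_{\ell(e)}$.

Finally, both barriers of a subdivided arc have positive slack, so $\zeta_e\ge(-s_e)_+$. Together with (iii), this gives $\hat h\le h(y)$.
\end{proof}

\subsection{Energy Bounds}

Steps lower the total energy, while new barriers raise it only slightly.

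\begin{lemma}[Energy decrease]\label{lem:decrease}
Each step lowers $\Phi$ by at least $\epsilon/(4\alpha)$.
\end{lemma}
\begin{proof}
By \Cref{lem:stability}(i), the derivative of $\Phi$ along the step is at most $g(X)+x(\partial X)/(4\alpha)\le-\lambda/(2\alpha)+\lambda/(4\alpha)$. Multiply by $\eta=\epsilon/\lambda$.
\end{proof}

\begin{lemma}[Energy bound]\label{lem:energy}
Between steps, we have $0\le\Psi\le\Phi\le N+LM\le2N$. Every barrier satisfies $\rho/2\le s\le S/2$, every intact arc has $s_e\ge\sigma_{\ell(e)}/2$, and \Cref{lem:stability}(ii) also holds for the root. There are at most $8\alpha N/\epsilon$ steps, and their total movement is at most $8\alpha N$.
\end{lemma}
\begin{proof}
We use induction on time. A new wall has $\rho\ge\sigma_0/2=1/(2S)$, and the barriers of a subdivision have $\rho\ge\mu/u_e\ge1/S$. A subdivision also lowers $\hat h$ by $\mu$; for the initial subdivisions, this is relative to $h(y)$. So each new barrier accounts for an increase of at most $2+\ln(2S^2)\le L$ in $\Phi$. Deleting a barrier does not increase $\Phi$. The initial gap contributes at most $D/\mu=N$, so $\Phi\le N+LM$.

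After the next step or creation, every barrier still has slack at most $S$, by the induction hypothesis and \Cref{lem:stability}(i). So all terms of $\Phi$ are non-negative. In particular $(\rho/s)^p\le2N\le2^p$, which gives $s\ge\rho/2$. The first wall on an arc has $\rho\ge\sigma_{\ell(e)}$ by \Cref{lem:stability}(iii), so intact arcs have $s_e\ge\sigma_{\ell(e)}/2$.

We also get $\OPT-\hat h\le2D$. Hence $y$ has gap at most $2D$ and $|y(v)-y(r)|\le S/10$ for all $v$. This bounds the error in the root by $\sigma_L$ and gives $|s_e|\le3S/10$. As $h(y)-\hat h\le2D$, we have $\zeta_e\le(-s_e)_++2D$. So all barriers have slack at most $S/2$, completing the induction.

The steps lower $\Phi$ by at most $2N$ in total, and \Cref{lem:decrease} bounds their number.
\end{proof}

The spokes make steps more expensive, so they might seem to stop the phase too early. They do not, because the hierarchy lets us charge them to the walls.

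\begin{lemma}[Progress]\label{lem:progress}
When the phase stops, $y$ has gap at most $(1-\frac1{8p})D$, and $\OPT(E')\le\OPT+4pD$.
\end{lemma}
\begin{proof}
Take any potential $y^*$ on $V$, and extend it to the vertices $z_e$ so that $\zeta^*_e=(-s_e(y^*))_+$. Let $d=y^*-y$. For a barrier, let $s^*$ be its slack under $y^*$, and set $A=\sum_{\text{barriers}}\tilde x\,|s^*-s|$.

Extend $d$ to the centers by \Cref{thm:hierarchy}(c), and give spare vertices the value $d(r)$. A wall whose link has height $i$ has weight at least $1/(\Lambda\sigma_i)$. Multiplying (c) by $KS/\Gamma$ thus shows that the spokes contribute at most $A$ to the sum of $x(\{v,w\})|d(v)-d(w)|$ over all edges. So this sum is at most $2A$. Since the phase has stopped, every set $Y$ has $g(Y)\ge-x(\partial Y)/2$. Integrating over the sets $Y=\{d>\theta\}$ gives $\langle g,d\rangle\ge-A$.

On the other hand, every barrier satisfies $s^*-s\ge|s^*-s|-2s-2(-s^*)_+$. The last term vanishes for the barriers of subdivided arcs. The at most $2L$ walls on an intact arc $e$ have total weight at most $u_e/(2\mu)$, by Rule 3. Therefore
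\[ \langle g,d\rangle\le-\frac{h_{E'}(y^*)-\hat h}\mu-A+2\sum_{\text{barriers}}\tilde xs. \]
By \Cref{lem:stability}(i), $2\tilde xs\le3(p(\rho/s)^p+1)$. Combining the two bounds on $\langle g,d\rangle$ and taking the supremum over $y^*$, we obtain
\[ \OPT(E')-\hat h\le3\mu(p\Psi+M). \]
Let $D'=\OPT-\hat h$, which is at least the gap of $y$. \Cref{lem:energy} gives $\mu\Psi\le D-D'+\mu LM$, so
\[ D'\le\OPT(E')-\hat h\le3p(D-D')+6p\mu LM=3p(D-D')+D/2. \]
Hence $D'\le(1-\frac1{6p+2})D\le(1-\frac1{8p})D$. Since $D'\ge0$, the same inequality gives $\OPT(E')\le\hat h+4pD\le\OPT+4pD$.
\end{proof}

\subsection{Counting Barriers}

Resets and subdivisions are both paid for by movement. The resulting bounds do not grow with $K$, which is what lets us close the count.

\begin{lemma}\label{lem:events}
The sum of $\omega_0(v)$ over all resets of offsets $o_C(v)$ is at most $Zn$. At most $Zq$ arcs are subdivided initially or qualify for Rule 3.
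\end{lemma}
\begin{proof}
A freshly set offset of level $i$ has error at most $\sigma_i/2$. Before it is reset, its spoke must therefore accumulate movement at least $K\omega_0(v)/(2\Gamma)$. By \Cref{lem:energy}, the sum in question is at most $16\alpha\Gamma N/K=1152\,\alpha\Gamma pLJB\,n\le Zn$.

Now let a wall on $e$ qualify for Rule 3. By \Cref{lem:energy} and the definition of $\ell(e)$, we have $\tilde s\ge\sigma_{\ell(e)}/2>D/(2R\Lambda qu_e)$. Hence
\[ p(\rho/\tilde s)^p+1=\tilde x\tilde s>\frac{u_e}{4L\mu}\cdot\frac D{2R\Lambda qu_e}=\frac N{4\Gamma q}. \]
The right side is at least $4p$, so the energy of the wall has risen by at least $N/(8p\Gamma q)$ since its creation. As $|\psi'(s)|\le2\tilde x$ at all times, the wall has accumulated movement at least $N/(16p\Gamma q)$. There are thus at most $128\alpha p\Gamma q$ such walls. Adding the at most $q+2n$ initial subdivisions gives less than $Zq$.
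\end{proof}

For $i\le L$ and $j<J$, let $Q_{i,j}$ be the set of all arcs of $G$, of any rank and intact or not, that at some time have level $i$ and estimate at most $\theta_j\sigma_i$ in a home. An arc of rank $j$ needs a level-$i$ wall only if it lies in $Q_{i,j}$. The next lemma shows that walls keep most arcs of higher rank out of this set.

\begin{lemma}\label{lem:severed}
Suppose that $e\in Q_{i,j}$ has rank at least $j+1$ and is never subdivided. Then a split raised $e$ to level $i$, and that split severed the link of a wall on $e$.
\end{lemma}
\begin{proof}
Consider a time at which $e$ meets the definition of $Q_{i,j}$. Its slack is then at most $(\theta_j+4)\sigma_i\le2\theta_j\sigma_i$. If $e$ already has a level-$i$ wall, let $t_0$ be the time the wall was created. Otherwise let $t_0$ be the present time. By \Cref{lem:energy}, in both cases $e$ has slack at most $4\theta_j\sigma_i$ at time $t_0$. It has no level-$i$ wall before $t_0$.

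Suppose that a step occurs before $t_0$ while $e$ has level $i$, and take the last one. By $(\ast)$, the estimates of $e$ in its homes exceed $\theta_{j+1}\sigma_i$ before this step. So after the step its slack exceeds $(\theta_{j+1}-4)\sigma_i>4\theta_j\sigma_i$, a contradiction. Hence $e$ had slack at most $4\theta_j\sigma_i$ already when it reached level $i$.

The initial slack of $e$ is at least $\Lambda\sigma_{\ell(e)}$, so $i>\ell(e)$. Thus $e$ reached level $i$ through the split of a home $C$ of level $i-1$. Just before this split, its estimate in $C$ was at most $(4R\theta_j+4)\sigma_{i-1}\le\theta_{j+1}\sigma_{i-1}$. By $(\ast)$, it had a wall. The recorded slack of that wall was at most $8\theta_j\sigma_i=\theta_{j+1}\sigma_{i-1}\le\Lambda\sigma_{i-1}$, so its link had height at most $i-1$. Neither part of $C$ contains both endpoints, so the link was severed.
\end{proof}

\begin{lemma}\label{lem:count}
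With probability $1-O(n^{-3})$, the phase creates at most $M$ barriers.
\end{lemma}
\begin{proof}
Run the phase until it stops or is about to exceed $M$ barriers. Its \emph{transcript} lists the initial offsets, followed by all resets and splits in order. A reset is described by its cluster, vertex, and new offset. A split is described by its cluster and, for each vertex of $C'$, its name, its offset, and whether it also lies in $C''$.

By \Cref{thm:hierarchy}(b) and \Cref{lem:events}, the transcript has at most $Ln+4L^2n+Zn\le2Zn$ entries. An offset of level $i$ is a polynomially bounded integer multiple of $\sigma_i$, since each step changes $y(v)-y(z_C)$ by at most $\sigma_i$. So each entry has $O(\log n)$ bits.

The sets $Q_{i,j}$ are determined by the transcript and the input of the phase. They therefore belong to a family of at most $2^{LZn}$ sets that does not depend on the ranking of the phase. Apply \Cref{lem:sampling} to this family with $t=LZn$.

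For each $j<J$, \Cref{lem:severed}, \Cref{thm:hierarchy}(b), and \Cref{lem:events} give
\[ \sum_i\#_{j+1}(Q_{i,j})\le Kn+(L+1)Zq\le2Kn. \]
So the number of walls that have been created or are currently required by $(\ast)$ is at most
\[ \sum_{j<J}\sum_i\#_j(Q_{i,j})\le J\big(4BKn+8B(L+1)LZn\big)\le5JBKn. \]
Subdivisions, including pending ones, account for at most $2Zq\le Kn$ more barriers. The total is at most $M$, so the phase is not about to exceed $M$ barriers.
\end{proof}

\subsection{Running Time}

We first finish the proof of \Cref{thm:phase}. By \Cref{lem:energy,lem:count}, there are $qn^{o(1)}$ steps, and hence $qn^{o(1)}$ reports and link updates. The hierarchy takes $qn^{o(1)}$ time, which also bounds the number of changes to clusters and weights. A weight change affects at most $2L$ spokes. So all classical work takes $qn^{o(1)}$ time.

To test an arc for $(\ast)$, we read its rank, its walls, whether it is intact, and the at most $2L$ offsets of each endpoint. This takes $\tilde O(1)$ time. By \Cref{thm:hierarchy}(b) and \Cref{lem:events}, the sum of $\omega_0(v)$ over all scans is at most $2Zn$. So there are at most $2Zn$ scans, and the scanned degrees sum to at most $2Zm$. The scans find at most $M$ arcs. By the Cauchy--Schwarz inequality, they take time
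\[ \tilde O\Big(\sqrt{2Zm\,(M+2Zn)}\Big)=\sqrt{mq}\cdot n^{o(1)}. \]
The initial search takes $\tilde O(\sqrt{mq})$ time. With \Cref{lem:progress}, this proves \Cref{thm:phase}.

We turn to \Cref{thm:main}, and suppose for now that a valid $k$ is known. Start with $y=0$ and $\tau=2mW^2$. The algorithm runs in \emph{stages}. At the start of a stage, $y$ has gap at most $D=4\Xi\tau k$ in the $\tau$-instance. This holds for the first stage because $h_\tau(0)\ge-mW^2$ and $\OPT_\tau\le mW^2+\tau k$.

While $D>\tau k$, we run a phase on the $\tau$-instance with $q=\Xi D/\tau$, and multiply $D$ by $1-\frac1{8p}$. The hypothesis of \Cref{thm:phase} holds: at most $q$ arcs are critical by \Cref{lem:critical}, and for every other arc, capacity times slack in the $\tau$-instance is at least $\tau_e/2\ge\tau/\Xi=D/q$. A stage has $O(\log^2n)$ phases, each with $q\le4\Xi^2k$.

At the end of the stage, the gap is at most $\tau k$, so at most $\Xi k$ arcs are critical. Only critical arcs contribute to the sum in $h_{\tau/2}(y)$. Hence $h_{\tau/2}(y)\ge h_\tau(y)-\Xi\tau k$. As $\OPT_{\tau/2}\le\OPT_\tau$, we can halve $\tau$ and begin the next stage.

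We stop after the first stage with $\tau\le1/(20pm)$, so there are $O(\log n)$ stages. Let $E'$ be the set returned by the last phase, which has $D\le2\tau k$. We compute an optimal flow $f$ on $E'$ under the original costs, in $|E'|^{1+o(1)}$ time~\cite{CKL22}. Its cost is at most
\[ \OPT_\tau(E')\le\OPT_\tau+8p\tau k\le h_\tau(y)+9p\tau k\le h_\tau(y)+\tfrac12. \]
On the other hand, $\OPT\ge h(y)\ge h_\tau(y)-\tau m>h_\tau(y)-\frac12$. Both $\OPT$ and the cost of $f$ are integers, so $f$ is optimal. The total time is $\sqrt{mk}\cdot n^{o(1)}$.

If $k$ is unknown, we try $k=n,2n,4n,\dots$, capped at $m$, and cut off each attempt at its time bound. An attempt ends by evaluating $h_\tau(y)$ with Grover search, which for a valid $k$ finds at most $\Xi k$ non-zero terms. It accepts if $f$ is an integral flow of cost at most $h_\tau(y)+\frac12$. The lower bound on $\OPT$ above does not depend on $k$, so an accepted flow is optimal. This proves \Cref{thm:main}.

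For \Cref{cor:main}, an uncapacitated instance with a finite optimum has an optimal flow supported on a forest, with values at most $\|b\|_1$. So we may impose the capacity $\|b\|_1+1$ on every arc, and then $k<n$. Assignment and optimal transport are the case of a complete bipartite graph. Maximum-weight bipartite matching becomes a circulation problem after adding a source, a sink, and $O(n)$ arcs, and an integral circulation then uses $O(n)$ arcs.

\section{Dynamic Cluster Hierarchy}\label{sec:hierarchy}

It remains to construct the hierarchy. We repeat its definition and guarantee for convenience.

\HierarchyDefinition*
\HierarchyTheorem*

\subsection{Detecting Sparse Cuts}

Let $\phi=1/L^2$. A \emph{tree cut sparsifier} of quality $\beta$ for a capacitated undirected graph $H$ is a capacitated tree whose nodes include those of $H$, such that for any two disjoint sets of nodes of $H$, the minimum cut separating them in the tree is between $1$ and $\beta$ times the minimum cut separating them in $H$.

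\begin{theorem}[\cite{BCK24}]\label{thm:tree}
For a graph with $m'$ edges and polynomially bounded capacities that undergoes $\tilde O(m')$ edge insertions and deletions, a tree cut sparsifier of quality $(m')^{o(1)}$ can be maintained deterministically in total time $(m')^{1+o(1)}$.
\end{theorem}

\begin{lemma}\label{lem:detect}
Let $H$ be a dynamic graph of size at most $n^3$, with capacities in $[n^{-3},n^3]$ and node weights $\omega$ in $\{0\}\cup[1,n^3]$. In amortized $n^{o(1)}$ time per change to a node, edge, or weight, we can maintain one of the following:
\begin{itemize}
\item a cut $(A,\bar A)$ with $\omega(A)\le\omega(\bar A)$ and capacity less than $\phi\,\omega(A)$, where $A$ can be listed in $\tilde O(|A|)$ time; or
\item a guarantee that every cut $(A,\bar A)$ has capacity at least $\frac\phi\alpha\min\{\omega(A),\omega(\bar A)\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Add as many spare nodes as the size of $H$, to serve later node insertions, and connect all nodes by a star of capacity $n^{-10}$. Apply \Cref{thm:tree}, rebuilding whenever the number of changes reaches the size at the last build. We pad small graphs to $n^\delta$ edges so that their capacities are polynomial in their size. Letting $\delta$ tend to zero slowly enough, the quality $\beta$ and the amortized time are $n^{o(1)}$.

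Root the tree at a weighted centroid, so that the weight below each edge is at most half of the total. Look for an edge whose capacity is less than $\phi$ times the weight below it. Top trees~\cite{AHLT05} support this in $\tilde O(1)$ time per change to the tree: such a change, or a change of root, only shifts or negates the weights below the edges of $O(1)$ paths. If there is such an edge, the nodes of $H$ below it form the set $A$.

Otherwise, take any cut $(A,\bar A)$ of $H$ and a minimum set of tree edges separating $A$ from $\bar A$. One of the two sides is entirely separated from the root, so each of its nodes lies below one of these edges. The edges thus have total capacity at least $\phi\min\{\omega(A),\omega(\bar A)\}$. The star has total capacity at most $n^{-6}$, and non-zero weights are at least $1$. So the guarantee holds for $\alpha\ge2\beta$.
\end{proof}

\subsection{Splitting Clusters}

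Initially $\omega=\omega_0$. Whenever a link is inserted, we add $n/M$ to the weights of its endpoints, which adds at most $2n$ in total.

For each cluster $C$ of level $i<L$, we apply \Cref{lem:detect} to a graph $H_C$. Its nodes are the vertices of $C$, with weights $\omega$, and the children of $C$, with weight zero. Each child is joined to each of its vertices $v$ by an edge of capacity $\omega(v)$. Each link of height at most $i$ contained in $C$ is an edge of capacity $1/K$.

If some $H_C$ has a cut $(A,\bar A)$ from \Cref{lem:detect}, we offer the following split. The new cluster $C'$ consists of the vertices in $A$ and all vertices of the children in $A$, and it adopts those children. The cluster $C''$ is formed from $\bar A$ in the same way. We then double the weight of every vertex in $C'\cap C''$. If no graph has such a cut, the data structure is settled.

\paragraph{Proof of (a) and (b).} Consider a split, and let $a=\omega(A)\ge1$ be measured before it. Each vertex $v\in C'\cap C''$ lies on the opposite side from some child that contains it, so the cut has an edge of capacity $\omega(v)$ at $v$. Each severed link is also an edge of the cut. Therefore
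\begin{equation}\label{eq:cut}
\omega(C'\cap C'')+\frac{\text{number of severed links}}K\le\phi a.
\end{equation}
In particular, $\omega(C')\le2a$ even after the doubling.

We show by induction that the values $a$ sum to at most $L^2n$. If this holds for all earlier splits, then \eqref{eq:cut} gives $\omega(V)\le3n+2n+n=6n$ before the current split, and $\omega(V)\le12n$ after it. The number of clusters containing a vertex grows, by one, only when its weight doubles. So this number is at most $L+1+\log(12n)\le2L$.

Let $P=\sum_C\omega(C)\log\omega(C)\ge0$, summed over clusters other than the root. Each unit of weight added to a cluster raises $P$ by at most $2\log n$. Initially $P\le6Ln\log n$, and link insertions add at most $8Ln\log n$. We view a split in two parts. Replacing $C$ by the disjoint sets $A\cap V$ and $\bar A\cap V$ lowers $P$ by at least $a$. Adding the shared vertices and doubling their weights then raises $P$ by at most $(2L+1)\phi a\cdot2\log n\le a/2$. Hence the values $a$ sum to at most $28Ln\log n\le L^2n$. This completes the induction, and (a) and (b) follow from \eqref{eq:cut}.

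\paragraph{Proof of (c).} Let $d(C)$ be an $\omega$-weighted median of $d$ on $C$, and let $\Delta(C)=\sum_{v\in C}\omega(v)|d(v)-d(C)|$. Now $d$ is defined on all nodes of $H_C$. Apply the guarantee of \Cref{lem:detect} to the cuts $\{d>\theta\}$ and integrate over $\theta$. Because $d(C)$ is a median, the weight of the lighter side integrates to $\Delta(C)$. Since $\alpha/\phi=R/2$, we obtain
\[ \Delta(C)\le\frac R2\Bigg(\sum_{\text{children }\hat C\text{ of }C}\Delta(\hat C)+\frac1K\sum_{\text{links }\{v,w\}\text{ in }H_C}|d(v)-d(w)|\Bigg). \]
Divide by $R^i$, where $i$ is the level of $C$, and sum over all clusters other than the root. The children contribute at most half of the left side of (c). Each link appears in at most $2L$ graphs, all of level at least its height. Rearranging gives (c).

\paragraph{Running time.} A link update or a weight change causes $O(L)$ changes to the graphs $H_C$. For a split, we build $H_{C'}$ from scratch, obtain $H_{C''}$ from $H_C$ by deletions, and update the graph of the parent. Every edge involved has an endpoint in $C'$. A vertex $v$ has $O(L)$ edges to children and at most $\omega(v)M/n$ links. So the split takes $(L+M/n)\,\omega(C')\,n^{o(1)}$ time, which sums to $Mn^{o(1)}$ over all splits. This proves \Cref{thm:hierarchy}.

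\section{Conclusion}

Three questions remain. The first is whether the factor $n^{o(1)}$ can be made polylogarithmic, as was recently announced for classical minimum-cost flow~\cite{NL26}. Better data structures alone would not suffice here, because our ranks lose both $B$ and $R^J$, and one of these is always superpolylogarithmic.

Second, the algorithm searches the arcs entering a vertex as well as those leaving it. A cost matrix provides both, but an adjacency list may provide only outgoing arcs. We do not know whether \Cref{thm:main} holds with such one-sided access.

Third, a weighted matching in a non-bipartite graph also has only $O(n)$ edges, so one may hope to find it in $\sqrt{mn}\cdot n^{o(1)}$ quantum time. Its dual has variables for odd sets, and our steps along cuts do not account for them.

\end{document}
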